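\documentclass[10pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\allowdisplaybreaks[4]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\def\ve{\varepsilon}
\def\ka{\kappa}
\def\vt{\vartheta}
\def\R{\mathbb{R}}
\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}
\def\cE{\mathcal{E}}
\def\cD{\mathcal{D}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\fD{\mathfrak{D}}
\def\fc{\mathfrak{c}}
\def\sA{\mathsf{A}}
\def\sB{\mathsf{B}}
\def\tZ{\widetilde Z}
\def\tU{\widetilde U}
\def\ddt{\frac{d}{dt}}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Global Well-posedness for the Three Dimensional Boltzmann and
Navier-Stokes-Fourier Equations at Exponentially Large Reynolds Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
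We consider localized sound waves of amplitude $\ve$ for the hard sphere
Boltzmann equation with Knudsen number $\ka$, and for the compressible
Navier-Stokes-Fourier system with viscosity $\ka$. We prove global existence
with bounds independent of $\ka$ when $\ve\log(1/\ka)$ stays below the
John-Hörmander constant of the data, and show that this constant is the exact
threshold for such bounds. In the same range the Navier-Stokes-Fourier
approximation of the Boltzmann equation holds uniformly for all time.
\end{abstract}

\section{Introduction}
The Boltzmann equation is the basic model of a rarefied gas, and the
compressible Euler and Navier-Stokes-Fourier systems are its classical fluid
approximations. For hard spheres in the Euler scaling it reads
\begin{equation}\label{B}
\partial_tF+v\cdot\nabla F=\frac1\ka Q(F,F),\qquad (x,v)\in\R^3\times\R^3,
\end{equation}
where $0<\ka\le1$ is the Knudsen number, $\nabla=\nabla_x$, and
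\[
Q(F_1,F_2)=\int_{\R^3}\int_{\mathbb S^2}|(v-v_*)\cdot\omega|
\big[F_1(v_*')F_2(v')-F_1(v_*)F_2(v)\big]\,d\omega\,dv_*,
\]
with $v'=v-((v-v_*)\cdot\omega)\omega$ and $v_*'=v+v_*-v'$. The density $\rho$,
velocity $u$ and temperature $\theta$ of $F$ satisfy
\begin{equation}\label{CL}
\begin{cases}
\partial_t\rho+\dv(\rho u)=0,\\
\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla p+\dv\Pi=0,\\
\partial_t\big(\frac{p}{\gamma-1}+\frac{\rho|u|^2}2\big)
+\dv\big[\big(\frac{\gamma p}{\gamma-1}+\frac{\rho|u|^2}2\big)u\big]+\dv q=0.
\end{cases}
\end{equation}
Here $p=\rho\theta$, $\gamma=5/3$, and $\Pi,q$ are moments of the
non-Maxwellian part of $F$. Setting $\Pi=q=0$ gives the Euler system. The
Navier-Stokes-Fourier system is \eqref{CL}, with any $\gamma>1$, closed by
\begin{equation}\label{NS}
\Pi=-\ka\big[\eta(\theta)\sigma(u)+\zeta(\theta)(\dv u)I\big],\qquad
q=\Pi u-\ka\lambda(\theta)\nabla\theta,
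\end{equation}
where $\sigma(u)=\nabla u+\nabla u^\top-\frac23(\dv u)I$ and the functions
$\eta,\lambda>0$, $\zeta\ge0$ are smooth.

A perturbation of the rest state $(\rho,u,\theta)=(1,0,1)$ with amplitude $\ve$
and unit length scale has Reynolds number $\ve/\ka$. The classical global
theory is a theory of small Reynolds numbers. We refer to Ukai \cite{Ukai},
Guo \cite{Guo}, Liu-Yang-Yu \cite{LYY} and Bardos-Ukai \cite{BU} for \eqref{B},
and to Matsumura-Nishida \cite{MN} for the fluid system. Gallagher-Tristani
\cite{GT} treated \eqref{B} at a fixed Reynolds number of any size, provided the
limiting incompressible flow is regular. For barotropic fluids, Danchin
\cite{Dan} and Fang-Zhang-Zi \cite{FZZ} admitted larger acoustic data by means of
Strichartz estimates, whose gain is a power of the small parameter. The
Navier-Stokes-Fourier approximation of \eqref{B} for large times was studied in
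\cite{KMN,LYZ,DL}, again for data that are small in terms of $\ka$.

Much less is known when $\ka\ll\ve$. The Euler limits of Nishida \cite{Nis} and
Caflisch \cite{Caf}, and the acoustic limit in optimal scaling of Guo-Jang-Jiang
\cite{GJJ}, hold on finite time intervals. The acoustic limit of Golse-Levermore
\cite{GL} concerns renormalized solutions. There are global results near one
dimensional wave patterns, such as \cite{XZ}. As far as we know, it has been open
whether a localized three dimensional sound wave stays regular for all time when
$\ka$ is smaller than every power of $\ve$, and for which $\ka$ it obeys
estimates that are uniform in the hydrodynamic limit.

In this work we answer both questions. Put $c=\sqrt\gamma$,
$\beta=\sqrt{(\gamma-1)/\gamma}$, and use the pressure and entropy variables
\[
U=(a,u,z),\qquad a=c^{-1}\log p,\qquad
z=\beta\log\big(\theta^{1/(\gamma-1)}/\rho\big).
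\]
For \eqref{B} we write
\[
F=M_U+\sqrt\mu f,\qquad
M_U=\frac{\rho}{(2\pi\theta)^{3/2}}e^{-|v-u|^2/(2\theta)},\qquad \mu=M_0 .
\]
For the Navier-Stokes-Fourier system we set $f=0$. The Leray projector is denoted
by $\PP$, and $\QQ=I-\PP$.

Given $\varphi_0,\varphi_1\in C_c^\infty(\R^3)$, let $U^E_\ve$ be the potential
solution of the Euler system determined by
\begin{equation}\label{pot}
u=\nabla\varphi,\quad z=0,\quad
\theta=1-\beta^2\big(\partial_t\varphi+\tfrac12|\nabla\varphi|^2\big),\quad
(\varphi,\partial_t\varphi)|_{t=0}=\ve(\varphi_0,\varphi_1).
\end{equation}
The radiation field and the John-H\"ormander constant of these data are
\[
\Phi_0(\xi,\omega)=\frac1{4\pi}\Big(\frac1c\int_{x\cdot\omega=\xi}\varphi_1\,dS
-\partial_\xi\int_{x\cdot\omega=\xi}\varphi_0\,dS\Big),\qquad
\frac1{\tau_*}=\frac{\gamma+1}{2c}\max_{\R\times\mathbb S^2}
\big(-\partial_\xi^2\Phi_0\big).
\]
One has $\tau_*<\infty$ unless $\varphi_0=\varphi_1=0$, see
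\cite[Section 6.5]{Hor}.

Our main result is the following. The norm $\|\cdot\|_l$, defined in Section 2.2,
measures in $L^2$ up to $l$ translations, rotations and dilations.

\begin{thm}\label{thm1}
Consider either \eqref{B} or \eqref{CL}--\eqref{NS}. Let
$\varphi_0,\varphi_1\in C_c^\infty(\R^3)$ and $0<\tau<\tau_*$. There are
$\ve_0,\delta,K>0$ with the following property. Suppose
\[
0<\ve\le\ve_0,\qquad e^{-\tau/\ve}\le\ka\le1,
\]
and let $(U_0,f_0)$ be Schwartz data, with $F_0\ge0$ in the case of \eqref{B},
such that
\begin{equation}\label{data}
\|U_0-U^E_\ve(0)\|_{15}\le\delta\ve,\qquad \|f_0\|_{15}\le\ve,\qquad
\|(\PP u_0,z_0)\|_8\le\delta\ka .
\end{equation}
Then there is a unique global strong solution, and for all $t\ge0$,
\[
\|(U,f)(t)\|_{14}^2+\int_0^t\big(\ka\|\nabla U\|_{14}^2
+\ka^{-1}\|f\|_{14}^2\big)\,dt'\le K^2\ve^2,\qquad
\|(\PP u,z)(t)\|_8\le\ka .
\]
\end{thm}

The constant $\tau_*$ cannot be improved for any nonzero data.

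\begin{thm}\label{thm2}
Let $(\varphi_0,\varphi_1)\ne0$, $\ve_n\to0$ and
$\liminf\ve_n\log(1/\ka_n)\ge\tau_*$. For either model, the solutions with
$\ka=\ka_n$ and data $(U^E_{\ve_n}(0),0)$ satisfy
\[
\ve_n^{-1}\sup_t\|u_n(t)\|_{H^2}\to\infty,
\]
the supremum being taken over the lifespan.
\end{thm}

Below the threshold, the two models stay close for all time.

\begin{thm}\label{thm3}
Let $F$ be the solution of \eqref{B} in Theorem \ref{thm1}. Let $U'$ solve
\eqref{CL}--\eqref{NS} with data $U_0$, where $\gamma=5/3$, $\zeta=0$, and
$\eta(1),\lambda(1)$ are the Chapman-Enskog constants \eqref{CEconst}. If
$\ve_0,\delta$ are small enough, then
\[
\big\|\mu^{-1/2}(F-M_{U'})(t)\big\|_{L^2_{x,v}}
\le C\ve\big(\ka+e^{-c_0t/\ka}\big),\qquad 0\le t<\infty,
\]
with $C,c_0>0$ independent of $\ve$, $\ka$ and $t$.
\end{thm}

\begin{remark}
Take $\varphi_0=\varphi_1=0$, $\tau=1$ and $\ve=\min\{\ve_0,1/\log(e/\ka)\}$.
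Theorem \ref{thm1} then gives $\delta_0>0$ such that, for every $\ka\in(0,1]$,
the solution is global whenever
\[
\|(U_0,f_0)\|_{15}\le\frac{\delta_0}{\log(e/\ka)},\qquad
\|(\PP u_0,z_0)\|_8\le\delta_0\ka .
\]
\end{remark}
\begin{remark}
Vorticity and entropy do not disperse. The last condition in \eqref{data} says
that their own Reynolds number is small. It is void for irrotational isentropic
data, although neither property is preserved in time.
\end{remark}
\begin{remark}
Theorem \ref{thm2} asserts the loss of uniform bounds, not blow up. We do not
decide whether solutions are global beyond the threshold.
\end{remark}

The method comes from the work of Cai-Wang \cite{CW} on the inertial
Ericksen-Leslie system, which couples a wave map to a viscous fluid. Following
Kessenich \cite{Kes} and Cai-Lei-Lin-Masmoudi \cite{CLLM}, they apply the scaling
operator although it is not a symmetry, and absorb its commutators by the
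dissipation. They obtain the decay $t^{-1}$ without Lorentz invariance, in the
manner of Klainerman-Sideris \cite{KS}. They then compensate for this
nonintegrable rate by pairing it with the dissipation, which is square
integrable in time.

We carry this scheme over to the collision operator, and to a setting in which
the same unknown disperses and dissipates, the latter at the vanishing rate $\ka$.
Every cubic Euler term is estimated in two ways, so that a wave of size $\ve/t$
makes the energy grow at the rate
\[
\min\Big\{\frac\ve t,\ \frac{\ve^2}{\ka t^2}\Big\}.
\]
The integral of this rate is about $\ve\log(\ve/\ka)$, which explains the
threshold. The main obstacle is that the wave produces vorticity and entropy.
These must be kept of size $\ka$, which may be exponentially smaller than $\ve$.
We achieve this with the exact nonlinear structure of the Euler terms and two
corrections of order $\ka$. We also use the local Maxwellian decomposition of
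\cite{LYY}, with the weight $\ka^2$ on the top derivatives as in Duan-Yang-Yu
\cite{DYY}.

We close with some related work on inviscid and nearly inviscid waves. Small
Euler flows form singularities, by Sideris \cite{Sid85} and Christodoulou-Miao
\cite{CM}, while irrotational ones exist almost globally \cite{John,Hor,Sid91}.
Jonov-Sideris \cite{JS} used the scaling operator for a viscous scalar wave
equation. Their global result requires the product of the amplitude and the
non-null coefficients to be small compared with the viscosity. Rousset-Sun
\cite{RS} proved stability uniformly in the viscosity for the
Navier-Stokes-Poisson system, with vorticity of the size of the viscosity. There
the Klein-Gordon dispersion makes the inviscid flow itself global.

Section 2 sets up the vector fields and deduces Theorems \ref{thm1} and
\ref{thm2} from five a priori estimates. Section 3 proves the decay of the
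acoustic part, and Section 4 treats vorticity and entropy. The energy estimates
and the proof of Theorem \ref{thm3} are in Section 5.

\section{Preliminaries}
\subsection{Application of the vector fields}
Let $D_t=\partial_t+u\cdot\nabla$ and $\vt=\log\theta=\beta^2ca+\beta z$. The
system \eqref{CL} is equivalent to
\[
\begin{cases}
D_ta+c\dv u=-\beta^2c\,p^{-1}(\dv q-u\cdot\dv\Pi),\\
D_tu+c\theta\nabla a=-\rho^{-1}\dv\Pi,\\
D_tz=-\beta p^{-1}(\dv q-u\cdot\dv\Pi).
\end{cases}
\]
With summation over $i=1,2,3$, we abbreviate this as
\begin{equation}\label{fluid}
\partial_tU+A_i(U)\partial_iU=-B(U)J,\qquad
J=(\beta^2c\dv q,\ \dv\Pi,\ \beta\dv q).
\end{equation}
Here $B(0)=I$, and $A_0(U)=\mathrm{diag}(1,\theta^{-1}I,1)$ is a symmetrizer. We
write $N_E(U)=(A_i(U)-A_i(0))\partial_iU$.

For \eqref{B}, let
$\Gamma(h_1,h_2)=\mu^{-1/2}Q(\sqrt\mu h_1,\sqrt\mu h_2)$ and
$Lh=-\Gamma(\sqrt\mu,h)-\Gamma(h,\sqrt\mu)$. Denote the scalar product of $L^2_v$
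by $\langle\cdot,\cdot\rangle$. The kernel of $L$ has the orthonormal basis
\[
e=\Big(\frac{|v|^2}{\sqrt{15}},\ v,\ \frac{|v|^2-5}{\sqrt{10}}\Big)\sqrt\mu .
\]
Let $P$ be the orthogonal projection onto it, and $P^\perp=I-P$. Then
\[
h:=\mu^{-1/2}(F-\mu)=m+f,\qquad m=U\cdot e+g(U),\qquad Pf=0,
\]
where $g$ is smooth near $U=0$, takes values in the Schwartz class, and vanishes
to second order at $0$. Put $\cT=\partial_t+v\cdot\nabla$. Since $Q(M_U,M_U)=0$,
equation \eqref{B} has the two forms
\begin{equation}\label{kin}
\ka\cT h=-Lh+\Gamma(h,h)=-Lf+\cN,\qquad
\cN=\Gamma(m,f)+\Gamma(f,m)+\Gamma(f,f).
\end{equation}
With $\sA=(v\otimes v-\frac13|v|^2I)\sqrt\mu$ and
$\sB=\frac12v(|v|^2-5)\sqrt\mu$, we have
\begin{equation}\label{burnett}
\Pi=\langle\sA,f\rangle,\qquad q=\langle\sB,f\rangle,\qquad
P^\perp\cT(U\cdot e)=\sA:\nabla u+\sB\cdot\nabla\vt .
\end{equation}

A rotation $R$ acts on scalars, vector fields and kinetic functions by $a(Rx)$,
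$R^\top u(Rx)$ and $f(Rx,Rv)$, and in the usual way on tensors. Let
$\Omega_1,\Omega_2,\Omega_3$ be the generators of this action. All the equations
above are covariant. Let $S=t\partial_t+x\cdot\nabla$ and
$Y=(\partial_1,\partial_2,\partial_3,\Omega_1,\Omega_2,\Omega_3)$. For
$\alpha=(\alpha',j)$, put $j(\alpha)=j$ and
\[
Z^\alpha=Y^{\alpha'}S^j,\qquad \tZ^\alpha=Y^{\alpha'}(S+1)^j .
\]
These operators commute with $P$, $\PP$ and $\QQ$. If $\mathcal L$ is a covariant
linear differential operator, homogeneous of order $n$ in $(t,x)$ and with
coefficients independent of $(t,x)$, then
\begin{equation}\label{comm}
\tZ^\alpha\mathcal L=\mathcal L\,Y^{\alpha'}(S+1-n)^j .
\end{equation}
For $n=1$ the right side is $\mathcal LZ^\alpha$. For the collision term ($n=0$)
and the viscous terms ($n=2$) it contains further terms $\mathcal LZ^{\bar\alpha}$,
all with $j(\bar\alpha)<j(\alpha)$.

\subsection{Notations}
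We write $\|\cdot\|$ for the norm of $L^2_x$ or $L^2_{x,v}$. For a kinetic
function, $|\cdot|$ is the norm of $L^2_v$. Set
\[
|\phi|_l=\Big(\sum_{|\alpha|\le l}|Z^\alpha\phi|^2\Big)^{1/2},\qquad
\|\phi\|_l=\big\||\phi|_l\big\|_{L^2_x},\qquad
\|\phi\|_{l,\infty}=\big\||\phi|_l\big\|_{L^\infty_x}.
\]
For initial data, $S$ is read as $x\cdot\nabla$. Let $\langle v\rangle=(1+|v|^2)^{1/2}$
and $\nu=\langle v\rangle$. An extra subscript $\nu$ means that $\phi$ is
multiplied by $\nu^{1/2}$. Reordering the fields, or commuting them with $\nabla$,
gives equivalent norms.

The energy is
\[
\cE=\|(U,f)\|_{14}^2+\ka^2\|\nabla(U,f)\|_{14}^2,
\]
and the dissipation is
\[
\cD=\ka\|\nabla U\|_{14}^2+
\begin{cases}
\ka^{-1}\|f\|_{14,\nu}^2+\ka\|\nabla f\|_{14,\nu}^2&\text{for \eqref{B}},\\
\ka^3\|\nabla^2(u,\vt)\|_{14}^2&\text{for \eqref{NS}}.
\end{cases}
\]
The dissipative fluxes are measured by $G=\|f\|_{13}+\ka\|\nabla U\|_{13}$. For
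small $\cE$ and both models,
\begin{equation}\label{G}
\|(\Pi,q)\|_{13}\lesssim G,\qquad G^2\lesssim\ka\cD .
\end{equation}

For \eqref{NS}, let $\eta_0,\zeta_0,\lambda_0$ be the values of
$\eta,\zeta,\lambda$ at $\theta=1$. For \eqref{B}, let $\zeta_0=0$ and
\begin{equation}\label{CEconst}
\eta_0=\frac1{10}\sum_{i,k}\langle L^{-1}\sA_{ik},\sA_{ik}\rangle,\qquad
\lambda_0=\frac13\sum_i\langle L^{-1}\sB_i,\sB_i\rangle .
\end{equation}
The linearized dissipative operator is
\[
\fD U=\big(\beta^2c\lambda_0\Delta\vt,\ \eta_0\dv\sigma(u)+\zeta_0\nabla\dv u,\
\beta\lambda_0\Delta\vt\big),
\]
and $-\int U\cdot\fD U\gtrsim\|\nabla(u,\vt)\|^2$. We also put
\[
J^\sharp[f]=\big(\beta^2c\dv\langle L^{-1}\sB,f\rangle,\
\dv\langle L^{-1}\sA,f\rangle,\ \beta\dv\langle L^{-1}\sB,f\rangle\big).
\]
The acoustic part of the solution is $W=(a,\QQ u)$, and its slow part is
$V=(\PP u,z)$. The corrected unknowns are
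\[
\tU=(\tilde a,\tilde u,\tilde z)=U-\ka J^\sharp[f],\qquad
X=(w,y)=\big(\PP\tilde u,\ \tilde z+\ka\beta^3\lambda_0\dv\tilde u\big).
\]
They satisfy
\begin{equation}\label{XV}
\|X-V\|_9\lesssim\ka\|\nabla U\|_9+\ka\|f\|_{11}
\lesssim\min\{G,\ka\cE^{1/2}\}.
\end{equation}
Finally, set
\[
\varpi=\langle t\rangle^{-1}\|U\|_{12},\qquad
\Lambda=\min\{\varpi,\ka^{-1}\varpi^2\},\qquad
\cM=\varpi+G+\|\nabla X\|_8 .
\]
Note that $\cM\lesssim\cE^{1/2}$. For $r_1,r_2\ge0$ and $\iota>0$, Young's
inequality gives
\begin{equation}\label{young}
\varpi\,r_1\min\{r_1,r_2\}\le\iota\ka r_2^2+C_\iota\Lambda r_1^2 .
\end{equation}
Unless stated otherwise, the constants in $\lesssim$ and $\simeq$ and the small
constants $c_0>0$ depend only on the model. No constant depends on $\ve$, $\ka$
or $t$.

\subsection{Ansatz for the continuity argument}
We use the standard local theory, see \cite{Guo,MN}. Data that are small in
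$H^4_xL^2_v$, or in $H^4$ for \eqref{NS}, have a unique local strong solution,
with $F\ge0$ for \eqref{B}. It can be continued as long as this norm stays small,
and it keeps any fixed finite number of translation and rotation derivatives and
of polynomial weights. The smallness required does not depend on $\ka$. For
\eqref{B} this is seen by rescaling time by $\ka$, since the transport term drops
out of the local energy estimate. For our data, $\cE$ is therefore finite and
continuous, and the computations below are justified.

We also need the theorem of John \cite{John} and H\"ormander
\cite[Section 6.5]{Hor}, applied to the equation of the potential in \eqref{pot}:
\[
\partial_t^2\varphi+2\nabla\varphi\cdot\nabla\partial_t\varphi
+\partial_i\varphi\,\partial_k\varphi\,\partial_i\partial_k\varphi
=\big[\gamma-(\gamma-1)(\partial_t\varphi+\tfrac12|\nabla\varphi|^2)\big]
\Delta\varphi .
\]

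\begin{lem}[\cite{John,Hor}]\label{JH}
Let $0<\tau<\tau_*$. For small $\ve$, the flow $U^E_\ve$ is smooth on
$[0,e^{\tau/\ve}]$, and on this interval
\[
\|U^E_\ve(t)\|_{15}+\langle t\rangle\|U^E_\ve(t)\|_{13,\infty}
\le C(\varphi_0,\varphi_1,\tau)\,\ve .
\]
For $0<s<\tau_*$ and $t=e^{s/\ve}$, the function
$\ve^{-1}ct\,\varphi(t,(ct+\xi)\omega)$ converges locally uniformly to
$\Phi(s,\xi,\omega)$ as $\ve\to0$, where $\Psi=\partial_\xi\Phi$ solves
\begin{equation}\label{burgers}
\partial_s\Psi+\frac{\gamma+1}{2c}\Psi\partial_\xi\Psi=0,\qquad
\Psi|_{s=0}=\partial_\xi\Phi_0 .
\end{equation}
\end{lem}
The displayed bounds are those by which the lifespan estimate is proved there.
The approximate solution satisfies them, and the remainder is $o(\ve)$ in the
energy norm with any fixed number of Klainerman's vector fields.

In Sections 3--5 we assume that, on an interval $[0,T]$,
\begin{equation}\label{small}
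\cE\le\delta_1^2,\qquad \|X\|_8\le\delta_1\ka,
\end{equation}
where $\delta_1$ is small and depends only on the model. We first prove the decay
and relaxation estimates
\begin{align}
\|W\|_{9,\infty}+\|U\|_{7,\infty}&\lesssim\cM,\label{P1}\\
G(t)&\lesssim(\ka+e^{-c_0t/\ka})\sup_{[0,t]}\cE^{1/2}.\label{P2}
\end{align}
We then construct $\cS\simeq\|X\|_8^2$ and $\widetilde\cE\simeq\cE$ such that
\begin{align}
\ddt\cS+c_0\ka\|\nabla X\|_8^2
&\lesssim(\Lambda+\cD)\cS+\ka^2\cD+\varpi G\,\cS^{1/2},\label{P3}\\
\ddt\widetilde\cE+c_0\cD
&\lesssim\big(\Lambda+\ka^{-1}\|\nabla X\|_8^2\big)\cE .\label{P4}
\end{align}
Finally, for $t\le\min\{T,e^{\tau/\ve}\}$ we show that
\begin{equation}\label{P5}
\|(U-U^E_\ve)(t)\|_{12}\lesssim
\Big(\|(U-U^E_\ve)(0)\|_{12}+\int_0^tG\Big)
\exp\Big(C\int_0^t\big(\cM+\|U^E_\ve\|_{13,\infty}\big)\Big).
\end{equation}
These five estimates imply the first two theorems.

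\begin{proof}[Proof of Theorem \ref{thm1}]
For later use we allow any $\ka\in(0,1]$, and take $T$ with
\begin{equation}\label{T}
\min\{T,\ka^{-1}\}\le e^{\tau/\ve}.
\end{equation}
Under the hypothesis of the theorem every $T$ satisfies \eqref{T}. Assume that on
$[0,T]$,
\begin{equation}\label{boot}
\cE(t)+\int_0^t\cD\le K^2\ve^2,\qquad \|X\|_8\le\delta_1\ka .
\end{equation}
We denote by $C_*$ constants that depend on $\varphi_0,\varphi_1,\tau$ but not on
$K$, and by $C_K$ constants that may also depend on $K$. We choose $K$ first, and
then $\delta$ and $\ve_0$. In particular \eqref{small} holds. By \eqref{data} and
\eqref{XV},
\[
\cE(0)\le C_*\ve^2,\qquad \|X(0)\|_8\le(\delta+C_*\ve)\ka .
\]

We begin with the slow part. By \eqref{boot} and \eqref{G},
$\varpi\le K\ve\langle t\rangle^{-1}$ and
$\|G\|_{L^2(0,T)}\lesssim K\ve\ka^{1/2}$. For $t\le\ka^{-1}$ we use
$\Lambda\le\varpi$, \eqref{P2} and \eqref{T}. For $t\ge\ka^{-1}$ we use
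$\Lambda\le\ka^{-1}\varpi^2$ and the fact that $\varpi$ has $L^2$ norm at most
$K\ve\ka^{1/2}$ there. This gives
\begin{equation}\label{ints}
\int_0^T\Lambda\le C_K,\qquad
\int_0^T\varpi G\lesssim K^2\ve^2\ka\Big(1+\frac\tau\ve\Big)\le C_K\ve\ka .
\end{equation}
Gronwall's inequality in \eqref{P3} now yields
\begin{equation}\label{Xbound}
\sup_{[0,T]}\|X\|_8^2+\ka\int_0^T\|\nabla X\|_8^2\le C_K(\delta+\ve)^2\ka^2 .
\end{equation}
For small $\delta,\ve_0$, this improves the second bound in \eqref{boot}.

Next we remove the dependence on $K$ from the first bound in \eqref{ints}. Let
$T_1=\min\{T,\ve/\ka\}$, so that $T_1\le e^{\tau/\ve}$. By the Cauchy-Schwarz
inequality and \eqref{Xbound},
\[
\int_0^{T_1}G\lesssim K\ve^{3/2},\qquad \int_0^{T_1}\cM\le C_K .
\]
Hence \eqref{P5} and Lemma \ref{JH} give
\begin{equation}\label{close}
\|U-U^E_\ve\|_{12}\le C_K(\delta+\ve^{1/2})\,\ve\qquad\text{on }[0,T_1].
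\end{equation}
For small $\delta,\ve_0$ we obtain $\|U\|_{12}\le C_*\ve$ on $[0,T_1]$. Splitting
the time axis at $\ve/\ka$ and $1/\ka$, we find
\[
\int_0^T\Lambda\le C_*+K\ve\log(1/\ve)+K^2\ve^2\le C_*+1 .
\]

By \eqref{Xbound} we may also assume $\ka^{-1}\int_0^T\|\nabla X\|_8^2\le1$. Then
\eqref{P4} gives
\[
\cE(t)+\int_0^t\cD\le C_*\ve^2 .
\]
We fix $K$ so that $K^2$ is twice the last constant. Both bounds in \eqref{boot}
are then strictly improved. By continuity the solution exists and satisfies
\eqref{boot}--\eqref{close} on every interval allowed by \eqref{T}. The bound for
$(\PP u,z)$ follows from \eqref{XV} and \eqref{Xbound}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Fix $0<s<\tau_*$ and put $t_n=e^{s/\ve_n}$. For large $n$ we have
$t_n\le\ve_n/\ka_n$. The preceding proof applies with $\tau=s$, $T=t_n$ and
$\delta=0$. So the solution exists up to time $t_n$, and by \eqref{close},
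\[
\|(u_n-u^E_{\ve_n})(t_n)\|_{H^2}=o(\ve_n).
\]
Let $\Phi_n(\xi,\omega)=\ve_n^{-1}ct_n\varphi(t_n,(ct_n+\xi)\omega)$. In polar
coordinates, for a bounded interval $I$ and large $n$,
\[
\sum_{k=1}^3\|\partial_\xi^k\Phi_n\|_{L^2(I\times\mathbb S^2)}
\lesssim\ve_n^{-1}\|u^E_{\ve_n}(t_n)\|_{H^2},
\]
with a constant independent of $I$. Lemma \ref{JH}, weak lower semicontinuity and
the Sobolev inequality in $\xi$ give
\[
\liminf_{n\to\infty}\ve_n^{-2}\|u_n(t_n)\|_{H^2}^2\gtrsim
\int_{\mathbb S^2}\sup_\xi|\partial_\xi\Psi(s,\xi,\omega)|^2\,d\omega .
\]
Let $\partial_\xi^2\Phi_0$ attain its negative minimum at $(\xi_0,\omega_0)$. On
the characteristic of \eqref{burgers} issuing from $(\xi_0,\omega)$,
\[
\partial_\xi\Psi=\frac{\partial_\xi^2\Phi_0(\xi_0,\omega)}
{1+\frac{\gamma+1}{2c}s\,\partial_\xi^2\Phi_0(\xi_0,\omega)} .
\]
The denominator is positive and $O(\tau_*-s+|\omega-\omega_0|^2)$. The last
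integral therefore tends to infinity as $s\uparrow\tau_*$.
\end{proof}

\subsection{Preliminary estimates}
We use the Sobolev inequalities
\begin{equation}\label{sob}
\|\phi\|_{L^6}\lesssim\|\nabla\phi\|,\qquad
\|\phi\|_{L^\infty}\lesssim\|\nabla\phi\|_{H^1},\qquad
\langle x\rangle|\phi(x)|\lesssim\|\phi\|_3 .
\end{equation}
The last one combines the Sobolev inequalities in $r=|x|$ and on $\mathbb S^2$,
and is used only for fluid quantities. Placing the factor of lower order in
$L^\infty$ gives, for $l\ge4$,
\begin{equation}\label{prod}
\sum_{l_1+l_2\le l}\big\||\phi|_{l_1}|\psi|_{l_2}\big\|
\lesssim\|\phi\|_l\|\psi\|_l .
\end{equation}
By a \emph{coefficient of order} $l\le14$ we mean a product
$\fc=\chi(U)Z^{\alpha_1}U\cdots Z^{\alpha_n}U$ with $\chi$ smooth, $n\ge1$ and
$\sum|\alpha_i|=l$. Under \eqref{small}, $\|U\|_{12,\infty}$ is small, and at most
one factor has order above $7$. Hence
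\begin{equation}\label{coef}
|\fc|\lesssim|U|_l,\qquad \|\nabla\fc\|\lesssim\|\nabla U\|_{14},\qquad
|\nabla\fc|\lesssim|\nabla U|_l\quad\text{if }l\le12 .
\end{equation}
These bounds apply to $g(U)$ with any polynomial weight in $v$. As $g$ is
quadratic and $U\cdot e\perp f$, we get
\begin{equation}\label{equiv}
\|h\|_{14}\simeq\|(U,f)\|_{14},\qquad
\|\nabla h\|_{14}\simeq\|\nabla(U,f)\|_{14},
\end{equation}
and the same with the weight $\nu$ on $h$ and $f$.

The commutators in \eqref{comm} are removed by the iteration lemma of
\cite{CLLM,CW}, in the following form.

\begin{lem}\label{iter}
Suppose that $d_\alpha,R\ge0$ and, for all $|\alpha|\le l$,
\[
\ddt E_\alpha+d_\alpha\le
C\sum_{|\bar\alpha|\le l,\ j(\bar\alpha)<j(\alpha)}d_{\bar\alpha}+R .
\]
Then a linear combination $E$ of the $E_\alpha$, with positive coefficients
depending only on $C$ and $l$, satisfies $\ddt E+c_0\sum d_\alpha\lesssim R$.
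\end{lem}
\begin{proof}
Multiply by $\iota^{j(\alpha)}$ and sum. The first term on the right contributes
at most $C'\iota\sum\iota^{j(\alpha)}d_\alpha$, which is absorbed for small
$\iota$.
\end{proof}

For hard spheres, $L$ is self-adjoint, and is the sum of a compact operator and
the multiplication by a function comparable to $\nu$. Moreover
\begin{equation}\label{L}
\langle L\phi,\phi\rangle\gtrsim|P^\perp\phi|_\nu^2,\qquad
|\nu^{-1/2}L\phi|\lesssim|P^\perp\phi|_\nu,
\end{equation}
see \cite[Chapter 7]{CIP}. In particular $\nu L^{-1}\sA$ and $\nu L^{-1}\sB$ belong
to $L^2_v$. The first bound of the next lemma is from \cite{GPS}.

\begin{lem}\label{Gam}
We have
\[
|\nu^{-1/2}\Gamma(\phi,\psi)|\lesssim|\phi||\psi|_\nu+|\phi|_\nu|\psi|,\qquad
|\nu^{-1}\Gamma(\phi,\psi)|\lesssim|\phi||\psi| .
\]
\end{lem}
\begin{proof}
The loss term at $v$ is bounded by $C\nu(v)|\psi(v)|\,\|\phi\|_{L^2_v}$. For
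$k=1,2$, the Cauchy-Schwarz inequality bounds the square of the gain term by
\[
C\nu(v)^k\iint|v'-v_*'|^{2-k}\phi(v_*')^2\psi(v')^2\,d\omega\,dv_* .
\]
Divide by $\nu^k$, integrate in $v$, and use $dv\,dv_*=dv'dv_*'$.
\end{proof}
Together with \eqref{prod}, this gives
\begin{equation}\label{N}
\|\nu^{-1/2}\cN\|_l\lesssim\cE^{1/2}\|f\|_{l,\nu},\qquad l=13,14 .
\end{equation}

The last lemma is Kawashima's thirteen moment estimate \cite{Kaw}.

\begin{lem}\label{macro}
There is a quadratic functional $\mathcal K$, with
$|\mathcal K(\phi)|\lesssim\|\phi\|\|\nabla\phi\|$, such that
\[
\ddt\mathcal K(\phi)+c_0\|\nabla P\phi\|^2
\lesssim\|\nabla P^\perp\phi\|^2+\|\nu^{-1/2}\cT\phi\|^2 .
\]
\end{lem}
\begin{proof}
In this proof only, write $P\phi=(a,u,z)\cdot e$, $\vt=\beta^2ca+\beta z$,
$\Pi=\langle\sA,\phi\rangle$ and $q=\langle\sB,\phi\rangle$. Taking moments of
$\cT\phi$ shows that
\[
\partial_ta+c\dv u,\quad \partial_tu+c\nabla a,\quad \partial_tz,\quad
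\partial_t\Pi+\sigma(u),\quad \partial_tq+\tfrac52\nabla\vt
\]
are bounded in $L^2$ by a multiple of
$R=\|\nabla P^\perp\phi\|+\|\nu^{-1/2}\cT\phi\|$. So are $\nabla\Pi$ and
$\nabla q$. For $\mathcal K=\int(\Pi:\nabla u+q\cdot\nabla\vt+\iota u\cdot\nabla a)$,
integration by parts gives
\[
\ddt\mathcal K+\|\nabla u\|^2+\tfrac52\|\nabla\vt\|^2+\iota c\|\nabla a\|^2
\le\iota c\|\dv u\|^2+CR(R+\|\nabla P\phi\|).
\]
It remains to take $\iota$ small and use Young's inequality.
\end{proof}

\section{Weighted $L^2$ estimates and decay of the acoustic part}
In this section we prove \eqref{P1}. Inside the sound cone, the scaling operator
gains a factor $t$ in $L^2$, as in \cite{KS,Sid97}. For $t\ge1$ let
$\chi=\chi_0(x/t)$, where $\chi_0$ is smooth, $0\le\chi_0\le1$, $\chi_0=1$ for
$|x|\le1/4$ and $\chi_0=0$ for $|x|\ge1/2$.

\begin{lem}\label{interior}
For $t\ge1$ and $|\alpha|\le10$,
\[
\|\chi\nabla Z^\alpha W\|\lesssim
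t^{-1}\|U\|_{11}+G+\cE^{1/2}\|U\|_{7,\infty}.
\]
\end{lem}
\begin{proof}
Write $Z^\alpha W=(a_\alpha,b_\alpha)$. By \eqref{fluid} and \eqref{comm},
\[
\partial_ta_\alpha+c\dv b_\alpha=H_1,\qquad
\partial_tb_\alpha+c\nabla a_\alpha=H_2 .
\]
Since $\QQ$ is bounded on $L^2$, \eqref{G} and \eqref{coef} give
\[
\|H\|\lesssim\|N_E(U)\|_{10}+\|B(U)J\|_{10}
\lesssim\cE^{1/2}\|U\|_{7,\infty}+G .
\]
Using $t\partial_t=S-x\cdot\nabla$, we rewrite the equations as
\[
ct\dv b_\alpha=x\cdot\nabla a_\alpha-Sa_\alpha+tH_1,\qquad
ct\nabla a_\alpha=x\cdot\nabla b_\alpha-Sb_\alpha+tH_2 .
\]
As $b_\alpha$ is curl free, the div-curl identity for $\chi b_\alpha$ shows that
$\|\chi\nabla b_\alpha\|\le\|\chi\dv b_\alpha\|+Ct^{-1}\|b_\alpha\|$. On the
support of $\chi$ we have $|x|\le t/2$. Therefore
\[
\big(c-\tfrac12\big)t\big(\|\chi\nabla a_\alpha\|+\|\chi\nabla b_\alpha\|\big)
\lesssim\|W\|_{11}+t\|H\| .
\]
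This proves the lemma, because $c>1$.
\end{proof}

\begin{proof}[Proof of \eqref{P1}]
Let $|\alpha|\le9$. If $t\le1$ or $|x|\ge t/4$, the last inequality in \eqref{sob}
gives $|Z^\alpha W|\lesssim\varpi$. In the remaining region we apply the second
inequality in \eqref{sob} to $\chi Z^\alpha W$. Derivatives of $\chi$ are
$O(t^{-1})$, so Lemma \ref{interior} yields
\[
\|W\|_{9,\infty}\lesssim\varpi+G+\cE^{1/2}\|U\|_{7,\infty}.
\]
By \eqref{sob} and \eqref{XV},
\begin{equation}\label{V}
\|V\|_{7,\infty}\lesssim\|\nabla V\|_8\lesssim\|\nabla X\|_8+G .
\end{equation}
We add the two estimates. Since
$\|U\|_{7,\infty}\le\|W\|_{9,\infty}+\|V\|_{7,\infty}$, the term containing
$\cE^{1/2}$ is absorbed.
\end{proof}

\section{Estimates for the vorticity and the entropy}
This section contains the proofs of \eqref{P2} and \eqref{P3}.

\subsection{Relaxation and the Chapman-Enskog form}
For \eqref{NS}, the estimate \eqref{P2} follows from the definition of $G$. For
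\eqref{B}, apply $\tZ^\alpha$ to the second form of \eqref{kin} and pair with
$Z^\alpha f$. Since $PZ^\alpha f=0$, \eqref{L} and \eqref{N} give, for
$|\alpha|\le l$ and $l=13,14$,
\begin{multline}\label{fen}
\frac12\ddt\|Z^\alpha f\|^2+\frac{c_0}\ka\|Z^\alpha f\|_\nu^2
+\int\langle\cT Z^\alpha m,Z^\alpha f\rangle\,dx\\
\le\frac C\ka\sum_{|\bar\alpha|\le l,\ j(\bar\alpha)<j(\alpha)}
\|Z^{\bar\alpha}f\|_\nu^2+\frac C\ka\cE^{1/2}\|f\|_{l,\nu}^2 .
\end{multline}
By \eqref{fluid} and \eqref{burnett},
\begin{equation}\label{Ut}
\|\partial_tU\|_l\lesssim\|\nabla(U,f)\|_l .
\end{equation}
Hence $\|\cT m\|_{13}\lesssim\cE^{1/2}$. Lemma \ref{iter} with $l=13$ and Young's
inequality give $E\simeq\|f\|_{13}^2$ with
$\ddt E+c_0\ka^{-1}E\lesssim\ka\cE$. This proves \eqref{P2}.

The next lemma puts the two models in a common form.

\begin{lem}\label{CE}
For both models,
\begin{equation}\label{CEeq}
\partial_t\tU+A_i(\tU)\partial_i\tU-\ka\fD\tU=\dv R_1+R_2,
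\end{equation}
where $\|R_1\|_9\lesssim\ka G$ and
\begin{equation}\label{R2}
|R_2|_8\lesssim\big(|U|_8+|\nabla U|_8+\Theta\big)\Theta,\qquad
\Theta=|f|_{11}+\ka|\nabla U|_9 .
\end{equation}
Any function satisfying \eqref{R2} obeys $\|R_2\|_8\lesssim\cM G$.
\end{lem}
\begin{proof}
For \eqref{NS} we have $\tU=U$. We take $R_1=0$ and $R_2=-B(U)J-\ka\fD U$. The
latter is a sum of terms $\ka\chi(U)U\nabla^2U$ and $\ka\chi(U)\nabla U\nabla U$
with smooth $\chi$, so \eqref{R2} holds.

For \eqref{B}, self-adjointness gives $J=J^\sharp[Lf]$. By \eqref{burnett},
\eqref{CEconst} and the invariance of $L$ under the orthogonal group,
$J^\sharp[\cT(U\cdot e)]=\fD U$. Inserting $Lf=\cN-\ka\cT h$, we get
\[
J=-\ka\fD U-\ka\partial_tJ^\sharp[f]-\ka J^\sharp[v\cdot\nabla f]
+J^\sharp[\cN-\ka\cT g(U)] .
\]
Thus \eqref{fluid} becomes \eqref{CEeq} with
\begin{align*}
\dv R_1&=\ka J^\sharp[v\cdot\nabla f]-\ka A_i(0)\partial_iJ^\sharp[f]
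+\ka^2\fD J^\sharp[f],\\
R_2&=-J^\sharp[\cN]+\ka J^\sharp[\cT g(U)]-(B(U)-I)J+N_E(\tU)-N_E(U).
\end{align*}
The first line is the divergence of a combination of moments of $\ka\nabla f$ and
$\ka^2\nabla^2f$. This gives the bound for $R_1$. In the second line, the second
inequality of Lemma \ref{Gam} gives
\[
|J^\sharp[\cN]|_8\lesssim\big(|U|_8+|\nabla U|_8+|f|_9\big)|f|_9 .
\]
For the next term we use $\cT g(U)=g'(U)\cT U$, $g'(0)=0$ and
$|\partial_tU|_9\lesssim|\nabla U|_9+|f|_{10}$. For the remaining ones we use
$B(0)=I$ and $|\tU-U|_9\lesssim\ka|f|_{10}$. This proves \eqref{R2}.

Finally, $\|\Theta\|_{L^2\cap L^\infty}\lesssim G$. Splitting $U$ into its acoustic
and slow parts, we bound the $L^2$ norm of the right side of \eqref{R2} by
\[
\|W\|_{9,\infty}\|\Theta\|+\big\||V|_8\big\|_{L^6}\|\Theta\|_{L^3}
+\|\nabla V\|_8\|\Theta\|_{L^\infty}+G^2 .
\]
This is $O(\cM G)$ by \eqref{P1}, \eqref{sob} and \eqref{V}.
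\end{proof}

\subsection{Generalized energy estimate for the slow part}
We now show that the acoustic part forces $X$ only through remainders of the size
found in Lemma \ref{CE}.

\begin{lem}\label{slow}
Let $\psi_1(y)=\beta^{-2}(e^{\beta y}-1)$ and $\psi_2(a)=e^{\beta^2ca}-1$. Then
\begin{equation}\label{sloweq}
\begin{cases}
\partial_tw-\ka\eta_0\Delta w
+\PP\big[\tilde u\cdot\nabla w+w\cdot\nabla\QQ\tilde u
+\psi_1(y)\nabla\psi_2(\tilde a)\big]=\PP(\dv R_3+R_4),\\
\partial_ty-\ka\beta^2\lambda_0\Delta y+\tilde u\cdot\nabla y=\dv R_5+R_6,
\end{cases}
\end{equation}
with $\|(R_3,R_5)\|_8\lesssim\ka G$ and $\|(R_4,R_6)\|_8\lesssim\cM G$.
\end{lem}
\begin{proof}
Apply $\PP$ to the velocity equation in \eqref{CEeq}. The term
$\QQ\tilde u\cdot\nabla\QQ\tilde u$ is a gradient. The pressure term is
\[
c\,e^{\beta\tilde z+\beta^2c\tilde a}\nabla\tilde a
=\beta^{-2}\nabla\psi_2(\tilde a)+\psi_1(\tilde z)\nabla\psi_2(\tilde a),
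\]
and its first part is a gradient too. The difference
$(\psi_1(y)-\psi_1(\tilde z))\nabla\psi_2(\tilde a)$ satisfies \eqref{R2}. This
gives the first equation.

Let $b=\beta^3\lambda_0$, and let subscripts $u,z$ denote components. By
\eqref{CEeq},
\begin{align*}
\partial_t\tilde z+\tilde u\cdot\nabla\tilde z
&=\ka\beta^2\lambda_0\Delta\tilde z+\ka bc\,\Delta\tilde a+(\dv R_1+R_2)_z,\\
\partial_t\dv\tilde u
&=-c\Delta\tilde a+\dv\big(-N_E(\tU)+\ka\fD\tU+\dv R_1+R_2\big)_u .
\end{align*}
The terms with $\Delta\tilde a$ cancel in the equation for
$y=\tilde z+\ka b\dv\tilde u$. We obtain the second equation with
\begin{align*}
R_5&=(R_1)_z+\ka b\big(\ka\fD\tU+\dv R_1+R_2\big)_u
-\ka^2b\beta^2\lambda_0\nabla\dv\tilde u,\\
R_6&=(R_2)_z+\ka b\big(\tilde u\cdot\nabla\dv\tilde u-\dv N_E(\tU)_u\big).
\end{align*}
Since $\ka\|\nabla^2\tU\|_8\lesssim G$ and $\cM\lesssim1$, we have
$\|R_5\|_8\lesssim\ka G$. The term $R_6$ satisfies \eqref{R2}.
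\end{proof}

\begin{proof}[Proof of \eqref{P3}]
Let $|\alpha|\le8$. Apply $\tZ^\alpha$ to \eqref{sloweq} and pair with
$Z^\alpha X$. The projector disappears because $\dv Z^\alpha w=0$. We split
$\tilde u=w+\QQ\tilde u$ and note that
$\|(\tilde a,\QQ\tilde u)\|_{9,\infty}\lesssim\cM$ by \eqref{P1}. There are three
kinds of nonlinear terms, always with $|\alpha_1|+|\alpha_2|\le8$.

\textbf{Transport by the acoustic part.} The integrals
$\int(Z^{\alpha_1}\QQ\tilde u\cdot\nabla Z^{\alpha_2}X)\cdot Z^\alpha X$ are bounded
by $C\cM\|X\|_8\|\nabla X\|_8$. They are also bounded by $C\cM\|X\|_8^2$, directly
if $|\alpha_2|<|\alpha|$, and after integration by parts if $\alpha_2=\alpha$.

\textbf{Stretching and baroclinic terms.} These are the integrals of
\[
(Z^{\alpha_1}w\cdot\nabla Z^{\alpha_2}\QQ\tilde u)\cdot Z^\alpha w
\qquad\text{and}\qquad
Z^{\alpha_1}\psi_1(y)\,\nabla Z^{\alpha_2}\psi_2(\tilde a)\cdot Z^\alpha w .
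\]
They are bounded by $C\cM\|X\|_8^2$. After moving the gradient off the acoustic
factor, they are also bounded by $C\cM\|X\|_8\|\nabla X\|_8$.

\textbf{Transport by the slow part.} We have
$\|Z^{\alpha_1}w\cdot\nabla Z^{\alpha_2}X\|\lesssim\|\nabla X\|_8^2$. Here we use
$L^\infty\times L^2$ if $|\alpha_1|\le7$, and $L^6\times L^3$ if $|\alpha_1|=8$.

The diffusion terms are handled by \eqref{comm} and Lemma \ref{iter}. We get
$\cS\simeq\|X\|_8^2$ with
\begin{multline*}
\ddt\cS+c_0\ka\|\nabla X\|_8^2\lesssim
\cM\|X\|_8\min\{\|X\|_8,\|\nabla X\|_8\}\\
+\|X\|_8\|\nabla X\|_8^2+\ka G\|\nabla X\|_8+\cM G\|X\|_8 .
\end{multline*}
Now insert $\cM=\varpi+G+\|\nabla X\|_8$. The term with $\varpi$ and the minimum is
covered by \eqref{young}. The terms $\|X\|_8\|\nabla X\|_8^2$ are absorbed, since
$\|X\|_8\le\delta_1\ka$. By $G^2\lesssim\ka\cD$,
\[
G(\|X\|_8+\ka)\|\nabla X\|_8+G^2\|X\|_8
\le\iota\ka\|\nabla X\|_8^2+C_\iota\cD(\cS+\ka^2).
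\]
Only $\varpi G\|X\|_8$ is left, and \eqref{P3} follows.
\end{proof}

\section{The energy estimates}
It remains to prove \eqref{P4}, \eqref{P5} and Theorem \ref{thm3}.

\subsection{Generalized energy estimate for the fluid variables}
Put $\mathcal C=\cM\|U\|_{14}\min\{\|U\|_{14},\|\nabla U\|_{14}\}$.

\begin{lem}\label{fluiden}
For both models and $|\alpha|\le14$,
\[
\frac12\ddt\int A_0(U)Z^\alpha U\cdot Z^\alpha U+\int Z^\alpha U\cdot\tZ^\alpha J
\le C\big(\mathcal C+\cE^{1/2}\cD\big).
\]
\end{lem}
\begin{proof}
Apply $\tZ^\alpha$ to \eqref{fluid} and pair with $A_0(U)Z^\alpha U$. In the
principal term we use the symmetry of $A_0A_i$, and we compute $\partial_tA_0(U)$
from \eqref{fluid}.

The errors that do not contain $J$ have the form
\[
I=\int\fc\;\nabla Z^{\alpha_0}U\;Z^\alpha U,
\]
where $\fc$ is a coefficient of order $l$, $l+|\alpha_0|\le14$ and
$|\alpha_0|\le13$. If $l\le7$, then \eqref{P1} and \eqref{coef} give
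\[
|I|\lesssim\cM\|\nabla U\|_{13}\|U\|_{14}\lesssim\mathcal C .
\]
If $l\ge8$, then $|\alpha_0|\le6$, and $|I|\lesssim\cM\|U\|_{14}^2$. Integrating by
parts, we also have
\[
|I|\lesssim\|U\|_{6,\infty}\|\nabla(\fc\,Z^\alpha U)\|_{L^1}
\lesssim\cM\|U\|_{14}\|\nabla U\|_{14}.
\]
So again $|I|\lesssim\mathcal C$.

Since $A_0(0)=B(0)=I$, the errors that contain $J$ have the form
\[
\int\fc\;Z^\alpha U\;\nabla Z^{\alpha_0}(\Pi,q),\qquad l+|\alpha_0|\le14 .
\]
We move the gradient off the last factor. If $l\le7$ we put $\fc$ and $\nabla\fc$
in $L^\infty$. Otherwise we put $Z^{\alpha_0}(\Pi,q)$ in $L^\infty$. In both cases
the bound is $C\|U\|_{14}\|\nabla U\|_{14}\|(\Pi,q)\|_{14}$. This is
$O(\cE^{1/2}\cD)$, because $\|(\Pi,q)\|_{14}^2\lesssim\ka\cD$.
\end{proof}

For each model we shall construct $\widetilde\cE\simeq\cE$ such that
\begin{equation}\label{goal}
\ddt\widetilde\cE+c_0\cD\lesssim\mathcal C+\cE^{1/2}\cD .
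\end{equation}
This implies \eqref{P4}. Indeed, by \eqref{young} and \eqref{G},
\[
\mathcal C\le\iota\cD+C\cE^{1/2}\cD
+C_\iota\big(\Lambda+\ka^{-1}\|\nabla X\|_8^2\big)\cE,
\]
and the multiples of $\cD$ are absorbed.

\subsection{Higher-order energy estimate for the Boltzmann equation}
Consider \eqref{fen} with $l=14$, and write $m=U\cdot e+g(U)$. By \eqref{burnett},
\[
\int\langle\cT(Z^\alpha U\cdot e),Z^\alpha f\rangle
=\int\big(\nabla Z^\alpha u:Z^\alpha\Pi+\nabla Z^\alpha\vt\cdot Z^\alpha q\big)
=-\int Z^\alpha U\cdot\tZ^\alpha J .
\]
This cancels the corresponding term in Lemma \ref{fluiden}. By \eqref{prod} and
\eqref{Ut}, the contribution of $g(U)$ is at most
\[
C\|U\|_{14}\|\nabla(U,f)\|_{14}\|f\|_{14}\lesssim\cE^{1/2}\cD .
\]
Adding the two estimates and using Lemma \ref{iter}, we find
$E_1\simeq\|(U,f)\|_{14}^2$ with
\begin{equation}\label{E1}
\ddt E_1+c_0\ka^{-1}\|f\|_{14,\nu}^2\lesssim\mathcal C+\cE^{1/2}\cD .
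\end{equation}

For the top derivatives we use the first form of \eqref{kin}. Apply
$\nabla\tZ^\alpha$ and pair with $\ka\nabla Z^\alpha h$. By Lemma \ref{Gam} and
\eqref{prod}, the nonlinear term is at most
\[
C\ka\big(\|h\|_{14}\|\nabla h\|_{14,\nu}+\|h\|_{14,\nu}\|\nabla h\|_{14}\big)
\|\nabla h\|_{14,\nu}.
\]
This is $O(\cE^{1/2}\cD)$, since \eqref{equiv} gives
\[
\|h\|_{14,\nu}\lesssim\cE^{1/2}+\|f\|_{14,\nu},\qquad
\ka\|\nabla h\|_{14}\lesssim\cE^{1/2},\qquad
\|f\|_{14,\nu}\|\nabla h\|_{14,\nu}\lesssim\cD .
\]
By \eqref{L} and Lemma \ref{iter}, there is $E_2\simeq\ka^2\|\nabla h\|_{14}^2$
with
\begin{equation}\label{E2}
\ddt E_2+c_0\ka\|\nabla P^\perp h\|_{14,\nu}^2\lesssim\cE^{1/2}\cD .
\end{equation}

Finally, let $E_3=\ka\sum_{|\alpha|\le14}\mathcal K(Z^\alpha h)$, so that
$|E_3|\lesssim\cE$. The second form of \eqref{kin}, with \eqref{L} and \eqref{N},
gives $\|\nu^{-1/2}\cT h\|_{14}\lesssim\ka^{-1}\|f\|_{14,\nu}$. By Lemma
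\ref{macro},
\begin{equation}\label{E3}
\ddt E_3+c_0\ka\|\nabla Ph\|_{14}^2
\lesssim\ka\|\nabla P^\perp h\|_{14}^2+\ka^{-1}\|f\|_{14,\nu}^2 .
\end{equation}
By \eqref{E1}--\eqref{E3} and \eqref{equiv}, the functional
$\widetilde\cE=E_1+E_2+\iota E_3$ satisfies \eqref{goal} for small $\iota$.

\subsection{Higher-order energy estimate for the Navier-Stokes-Fourier system}
Here $J+\ka\fD U$ is the divergence of terms $\ka\chi(U)U\nabla U$. After
integration by parts, its contribution to Lemma \ref{fluiden} is
$O(\cE^{1/2}\cD)$. By \eqref{comm} and Lemma \ref{iter}, there is
$E_1\simeq\|U\|_{14}^2$ with
\[
\ddt E_1+c_0\ka\|\nabla(u,\vt)\|_{14}^2\lesssim\mathcal C+\cE^{1/2}\cD .
\]

For the top derivatives we pass to $(\varrho,u,\vt)$, where
$\varrho=\log\rho=ca-\vt$. This is a linear change of unknowns, and
\begin{align*}
D_t\varrho+\dv u&=0,\\
D_tu+\theta\nabla(\varrho+\vt)&=\ka(\fD U)_u+H_1,\\
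D_t\vt+(\gamma-1)\dv u&=\ka(\gamma-1)\lambda_0\Delta\vt+H_2 .
\end{align*}
The terms $H_1,H_2$ are sums of $\ka\chi(U)U\nabla^2(u,\vt)$ and
$\ka\chi(U)\nabla U\nabla U$. Hence
\begin{equation}\label{H}
\|H\|_{14}\lesssim\cE^{1/2}(\cD/\ka)^{1/2}.
\end{equation}
Apply $\nabla\tZ^\alpha$ and pair with
\[
\ka^2\,\mathrm{diag}\big(1,\theta^{-1}I,(\gamma-1)^{-1}\big)
\nabla Z^\alpha(\varrho,u,\vt).
\]
This matrix symmetrizes the first order part, which therefore contributes
$O(\ka^2\|U\|_{14}\|\nabla U\|_{14}^2)$. On the right sides, which occur only in
the equations for $u$ and $\vt$, we integrate by parts once. The resulting
multiplier has $L^2$ norm $O((\ka\cD)^{1/2})$. So $H$ contributes
$O(\cE^{1/2}\cD)$, and so do the terms containing $\theta^{-1}-1$ or
$\nabla\theta^{-1}$. Lemma \ref{iter} gives $E_2\simeq\ka^2\|\nabla U\|_{14}^2$
with
\[
\ddt E_2+c_0\ka^3\|\nabla^2(u,\vt)\|_{14}^2\lesssim\cE^{1/2}\cD .
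\]

Let $E_3=\ka\sum_{|\alpha|\le14}\int Z^\alpha u\cdot\nabla Z^\alpha a$. From
\eqref{fluid}, \eqref{H} and $\|N_E(U)\|_{14}\lesssim\cE^{1/2}\|\nabla U\|_{14}$,
\[
\ddt E_3+c_0\ka\|\nabla a\|_{14}^2\lesssim
\ka\|\nabla u\|_{14}^2+\ka^3\|\nabla^2(u,\vt)\|_{14}^2+\cE^{1/2}\cD .
\]
Since $z$ is a linear combination of $a$ and $\vt$, the functional
$\widetilde\cE=E_1+E_2+\iota E_3$ again satisfies \eqref{goal}. This completes the
proof of \eqref{P4}.

\subsection{Lower-order energy estimate near the Euler flow}
Write $U^E=U^E_\ve$ and $\widehat U=U-U^E$. Then
\[
\partial_t\widehat U+A_i(U)\partial_i\widehat U
=-\big(A_i(U)-A_i(U^E)\big)\partial_iU^E-B(U)J .
\]
By \eqref{G}, the norm $\|\cdot\|_{12}$ of the right side is at most
$C\|U^E\|_{13,\infty}\|\widehat U\|_{12}+CG$.

For $|\alpha|\le12$, commuting $\tZ^\alpha$ through the left side produces terms
$\fc\,\nabla Z^{\alpha_0}\widehat U$, where $\fc$ has order $l\ge1$ and
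$l+|\alpha_0|\le12$. If $l\le7$, then $|\fc|\lesssim\cM$. If $l\ge8$, then
\[
|\fc\,\nabla Z^{\alpha_0}\widehat U|
\lesssim\big(|U^E|_{12}+|\widehat U|_{12}\big)|\widehat U|_5
\lesssim\big(\cM+\|U^E\|_{12,\infty}\big)|\widehat U|_{12}.
\]
Also $\|(\partial_tU,\nabla U)\|_{L^\infty}\lesssim\cM$, by \eqref{fluid} and
\eqref{P1}. The energy estimate with the symmetrizer $A_0(U)$ gives
$E\simeq\|\widehat U\|_{12}^2$ with
\[
\ddt E\lesssim\big(\cM+\|U^E\|_{13,\infty}\big)E+GE^{1/2}.
\]
This proves \eqref{P5}, and with it Theorems \ref{thm1} and \ref{thm2}.

\subsection{Energy estimate for the difference of the two models}
\begin{proof}[Proof of Theorem \ref{thm3}]
Theorem \ref{thm1} applies to both solutions. In this proof, each of
$\varpi,\Lambda,G,\cM,\cD$ and $\|\nabla X\|_8$ denotes the sum of the two
corresponding quantities, and constants may depend on $K$ and $\tau$. The proof of
\eqref{ints}, together with \eqref{boot} and \eqref{Xbound}, gives
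\begin{equation}\label{both}
\int_0^\infty\big(\Lambda+\ka^{-1}\|\nabla X\|_8^2\big)\lesssim1,\qquad
\int_0^\infty\cD\lesssim\ve^2,\qquad \int_0^\infty\cM G\lesssim\ve\ka .
\end{equation}
Let $\tU$ be the corrected unknown of the Boltzmann solution, and now let
$\widehat U=\tU-U'=(\hat a,\hat u,\hat z)$ and
$\hat\vt=\beta^2c\hat a+\beta\hat z$. The two models have the same operator $\fD$,
so Lemma \ref{CE} gives
\begin{equation}\label{diff}
\partial_t\widehat U+A_i(U')\partial_i\widehat U-\ka\fD\widehat U
=-\big(A_i(\tU)-A_i(U')\big)\partial_i\tU+\dv R_1+R_2,
\end{equation}
with $\|R_1\|_9\lesssim\ka G$ and $\|R_2\|\lesssim\cM G$. We also have
\[
\|(\tU,U')\|_{1,\infty}\lesssim\cM,\quad \ka\|\nabla^2\widehat U\|\lesssim G,\quad
\|\nabla\widehat U\|\lesssim\ve,\quad \|\widehat U(0)\|\lesssim\ve\ka .
\]

Pair \eqref{diff} with $A_0(U')\widehat U$. The cubic terms have the form
$\int\chi(\tU,U')\nabla(\tU,U')\,\widehat U\,\widehat U$. We estimate them both
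directly and after integration by parts, as in Lemma \ref{fluiden}. When a
derivative falls on $\chi$ or on $A_0$, we use
$\|\nabla(\tU,U')\|_{L^3}\|\widehat U\|_{L^6}\lesssim\ve\|\nabla\widehat U\|$. The
part of $\partial_tA_0(U')$ that contains the fluxes contributes
$O(G\|\widehat U\|\|\nabla\widehat U\|)$ after integration by parts. The term
$\ka\int(A_0-I)\widehat U\cdot\fD\widehat U$ is $O(\cM G\|\widehat U\|)$. Thus
\begin{multline*}
\ddt\int A_0(U')\widehat U\cdot\widehat U+c_0\ka\|\nabla(\hat u,\hat\vt)\|^2
\lesssim\cM\|\widehat U\|\min\{\|\widehat U\|,\|\nabla\widehat U\|\}\\
+G(\|\widehat U\|+\ka)\|\nabla\widehat U\|+\cM G\|\widehat U\| .
\end{multline*}
Equation \eqref{diff} also shows that
$\|\partial_t\widehat U+A_i(0)\partial_i\widehat U\|\lesssim\ve\|\nabla\widehat U\|+G$.
Consequently
\[
\ddt\int\hat u\cdot\nabla\hat a+c\|\nabla\hat a\|^2
\le c\|\dv\hat u\|^2+C\big(\ve\|\nabla\widehat U\|+G\big)\|\nabla\widehat U\| .
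\]
For small fixed $\iota$, the functional
\[
E=\int A_0(U')\widehat U\cdot\widehat U+\iota\ka\int\hat u\cdot\nabla\hat a
+\ve^2\ka^2
\]
is equivalent to $\|\widehat U\|^2+\ve^2\ka^2$, and its dissipation controls
$\ka\|\nabla\widehat U\|^2$ when $\ve_0$ is small. By \eqref{young}, \eqref{G} and
Young's inequality,
\[
\ddt E\lesssim\big(\Lambda+\cD+\ka^{-1}\|\nabla X\|_8^2\big)E
+\ka^2\cD+\cM G\,E^{1/2}.
\]
Gronwall's inequality and \eqref{both} give $\|\widehat U(t)\|\lesssim\ve\ka$ for
all $t$. Since $\|U-\tU\|\lesssim\ve\ka$ and
\[
\|\mu^{-1/2}(F-M_{U'})\|\lesssim\|U-U'\|+\|f\|,
\]
the theorem follows from \eqref{P2}.
\end{proof}

\end{document}
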